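\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,color,mathrsfs,mathtools,amssymb,bbm}
\usepackage[colorlinks,citecolor=green,linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\1}{\mathbbm 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ppi}{{\boldsymbol\pi}}
\newcommand{\LIP}{{\rm LIP}_{bs}}
\newcommand{\lip}{{\rm lip}}
\newcommand{\Geo}{{\rm Geo}}
\newcommand{\OptGeo}{{\rm OptGeo}}
\newcommand{\CD}{{\sf CD}}
\newcommand{\MCP}{{\sf MCP}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\limi}{\varliminf}
\newcommand{\lims}{\varlimsup}
\newcommand{\fr}{\penalty-20\null\hfill\(\blacksquare\)}
\newcommand{\step}[1]{\par\noindent{\color{blue}\textsc{Step #1.}}}

\newtheorem{theorem}{Theorem}[section]
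\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[On branching in infinitesimally strictly convex spaces]
{On branching geodesics in infinitesimally strictly convex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that an infinitesimally strictly convex metric measure space
satisfying \(\CD(K,N)\) or \(\MCP(K,N)\), even only locally, is essentially
non-branching. On such spaces the quadratic Monge problem is therefore
uniquely solvable, the Curvature-Dimension condition has the local-to-global
property, and the Measure Contraction Property implies a
\((1,1)\)-Poincar\'e inequality.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Curvature-Dimension condition \(\CD(K,N)\) of Lott--Villani and Sturm
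\cite{LV,Sturm}, and the weaker Measure Contraction Property \(\MCP(K,N)\)
\cite{Ohta,Sturm}, hold in every finite-dimensional normed space. Hence they
do not prevent geodesics from branching. Much of the finer theory has been
built under the additional hypothesis that the space is \emph{essentially
non-branching}, meaning that optimal transport between absolutely continuous
measures only uses geodesics which do not branch. This is the case for the
existence of optimal maps \cite{CMo,Kell}, the globalization theorem
\cite{CMi,Li}, the sharp isoperimetric inequality under \(\MCP\) \cite{CS},
and the stability results of \cite{NRV}. Some such hypothesis is needed:
Rajala \cite{Raj16} found a space that satisfies \(\CD(0,4)\) locally and no
\(\CD(K,N)\) condition globally. Other pathologies are described in
\cite{KR,Mag}.

It is therefore important to know when essential non-branching holds. The
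fundamental result is due to Rajala and Sturm \cite{RS}, who deduced it from
the convexity of the entropy along \emph{every} Wasserstein geodesic. By
\cite{AGS14} this covers the \(\RCD\) spaces, \emph{i.e.}, the \(\CD\) spaces
whose Sobolev space \(W^{1,2}\) is Hilbert; see also \cite{GRS,Deng}, and
\cite{Schultz,HL} for other reinforcements of the curvature condition. The
passage from Hilbertianity to convexity along every geodesic uses the
contractivity of the heat flow, which fails in every non-Euclidean smooth
strongly convex normed space \cite{OS}.

Among normed spaces, however, branching is decided by strict convexity, and
not by the existence of a scalar product. Gigli \cite{Gigli} extended strict
convexity to metric measure spaces: \((\X,\sfd,\mm)\) is
\emph{infinitesimally strictly convex} if the convex function
\(\eps\mapsto|D(g+\eps f)|^2\) is \(\mm\)-a.e.\ differentiable at \(0\), for
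all \(f,g\) (Definition \ref{def:isc}). This is a first-order condition, much
weaker than Hilbertianity, and it involves no modulus of convexity or of
smoothness. The counterexamples quoted above are modelled on the
\(\ell^\infty\)-norm, which violates it. The question is whether this is the
only possible source of trouble:
\begin{center}
\emph{Is every infinitesimally strictly convex \(\CD(K,N)\) space essentially
non-branching?}
\end{center}
To our knowledge, this has been open outside the \(\RCD\) class. We answer it
affirmatively for all finite \(N\), under a much weaker curvature assumption.
More precisely, for infinitesimally strictly convex spaces we obtain the
following results:
\begin{itemize}
\item[\(\rm i)\)] If the space satisfies \(\CD(K,N)\), \(\CD_{loc}(K,N)\) or
\(\MCP(K,N)\), then it is essentially non-branching. Moreover, the quadratic
optimal transport from an absolutely continuous measure to an arbitrary one is
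unique and is induced by a map (Theorem \ref{thm:main}).
\item[\(\rm ii)\)] \(\CD_{loc}(K,N)\) implies \(\CD(K,N)\) (Corollary
\ref{cor:global}). So every counterexample to globalization must fail to be
strictly convex.
\item[\(\rm iii)\)] \(\MCP(K,N)\) implies a local \((1,1)\)-Poincar\'e
inequality (Corollary \ref{cor:PI}).
\end{itemize}
Items ii) and iii) follow from i) through the work of Cavalletti--Milman
\cite{CMi}, Li \cite{Li} and von Renesse \cite{vR}. Concerning iii),
Eriksson-Bique \cite{EB} proved that \(\MCP(K,N)\) gives a
\((1,p)\)-Poincar\'e inequality for \(p>N+1\), and asked whether \(p=1\) is
always allowed. We settle his question only in the strictly convex class, and
we do not treat the case \(N=\infty\) of i).
\medskip

Let us describe the proof of i). For one step we borrow a device with which Nobili,
Pasqualetto and Schultz \cite{NPS} showed that geodesic test plans detect the
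total variation: plans with a sharp compression bound can be assembled from short
polygonal pieces. In \cite{NPS} non-branching is an assumption. Here it is
the conclusion.

Suppose that two bundles of geodesics belong to the same optimal transport
problem and end in disjoint sets. Call \(E^1_t,E^2_t\) the regions that they
occupy at time \(t\), and let \(U_t\) and \(D_t\) be their union and their
intersection. We have to show that \(D_t\) is negligible.
\begin{itemize}
\item A polygonal construction (Theorem \ref{thm:plans}) gives two plans that
move \(\mm|_{E^1_t}\) and \(\mm|_{E^2_t}\) forwards, and a third one that
moves \(\mm|_{U_{t+h}}\) backwards. Their densities are at most \(1+O(h)\).
\item By strict convexity, the three plans have the same velocity field
(Proposition \ref{prop:velocity}), although their geodesics may differ.
\item We add the first two plans and subtract the third. Since
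\(\1_{E^1_t}+\1_{E^2_t}-\1_{U_t}=\1_{D_t}\), the fluxes cancel outside
\(D_t\). Testing with a Lipschitz cut-off of the compact set \(D_t\), we get
\[
\frac{\d}{\d t}\,\mm(D_t)\geq-C\,\mm(D_t).
\]
So an overlap of positive measure cannot disappear in finite time, whereas
\(D_1=\emptyset\).
\end{itemize}
The last point (Theorem \ref{thm:overlap}) is the new ingredient. Counting
masses alone would give the useless lower bound \(-C\,\mm(U_t)\). The other
ingredients have precedents. The discretisation of the target in Lemma
\ref{lem:hall}, and the treatment of the time \(t=0\), follow \cite{CH,CMo}.
Interpolations with bounded density in branching spaces go back to Rajala
\cite{Raj12}. Proposition \ref{prop:velocity} is an instance of Gigli's
principle of horizontal and vertical derivatives \cite{Gigli}.

\section{Preliminaries}
\subsection{Metric spaces and measure theory}
Throughout the paper, a metric measure space \((\X,\sfd,\mm)\) consists of a
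proper geodesic metric space and a boundedly-finite Borel measure with full
support. We denote by \(\Geo(\X)\) the space of constant-speed minimizing
geodesics \(\gamma\colon[0,1]\to\X\), with the uniform distance. We put
\(\e_t(\gamma)\coloneqq\gamma_t\) and
\(\ell(\gamma)\coloneqq\sfd(\gamma_0,\gamma_1)\). For \(t\in(0,1)\) we have
\begin{equation}\label{eq:triangle}
\sfd^2(x,y)\leq\frac{\sfd^2(x,z)}{t}+\frac{\sfd^2(z,y)}{1-t},
\quad\text{ for every }x,y,z\in\X.
\end{equation}
Equality holds if and only if \(z=\gamma_t\) for some geodesic \(\gamma\) from
\(x\) to \(y\), in which case \(z\) is called a \(t\)-intermediate point of
\((x,y)\). Given a compact set \(A\), we write \(A_{t,y}\) for the compact set
of all \(t\)-intermediate points of pairs \((x,y)\) with \(x\in A\).

We shall use the following form of the marriage theorem, due to Strassen
\cite{Strassen}.
\begin{lemma}\label{lem:strassen}
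Let \(R\subseteq\X\times\X\) be compact, with first projection \(P\). Put
\(R[A]\coloneqq\{y:(x,y)\in R\text{ for some }x\in A\}\). Let \(\mu,\nu\) be
finite measures, concentrated on \(P\) and \(R[P]\) respectively, such that
\(\mu(A)\leq\nu(R[A])\) for every compact \(A\subseteq P\). Then there is a
measure on \(R\) whose first marginal is \(\mu\) and whose second marginal is
at most \(\nu\).
\end{lemma}
\begin{proof}
Let \(\mathcal K\) be the set of second marginals of the measures on \(R\)
with first marginal \(\mu\). Both \(\mathcal K\) and
\(\{\nu':0\leq\nu'\leq\nu\}\) are convex and narrowly compact. If they were
disjoint, some \(g\in C(R[P])\) would satisfy
\(\int g\,\d\sigma>\int g^+\,\d\nu\) for all \(\sigma\in\mathcal K\). Choose
in a Borel way a minimum point \(T(x)\) of \(g\) on \(R[\{x\}]\). Then
\(T_\#\mu\in\mathcal K\), and \(R[A]\subseteq\{g>s\}\) whenever
\(A\subseteq\{g\circ T>s\}\). By inner regularity,
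\[
\int g\,\d T_\#\mu\leq\int_0^\infty\mu(\{g\circ T>s\})\,\d s
\leq\int_0^\infty\nu(\{g>s\})\,\d s=\int g^+\,\d\nu,
\]
a contradiction.
\end{proof}

\subsection{Test plans and infinitesimal strict convexity}
An \(\infty\)-test plan is a probability measure \(\ppi\) on \(C([0,1],\X)\),
concentrated on equi-Lipschitz curves, such that \((\e_t)_\#\ppi\leq C\mm\)
for some \(C\) and all \(t\). Let \(\LIP(\X)\) be the space of Lipschitz
functions with bounded support, and let
\(\lip f(x)\coloneqq\lims_{y\to x}|f(y)-f(x)|/\sfd(x,y)\).

Fix any exponent \(p\in(1,\infty)\), and denote by \(|Df|\) the minimal
\(p\)-weak upper gradient of \(f\in\LIP(\X)\). We only need the following
standard facts, for which we refer to \cite{AGS13,Gigli}:
\begin{itemize}
\item[\(\rm a)\)] \(|Df|\leq\lip f\) and
\(|D(\alpha f+\beta g)|\leq|\alpha||Df|+|\beta||Dg|\) hold \(\mm\)-a.e., for
all \(\alpha,\beta\in\R\).
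\item[\(\rm b)\)] \(|Df|=0\) holds \(\mm\)-a.e.\ on each level set of \(f\).
\item[\(\rm c)\)] If \(\ppi\) is an \(\infty\)-test plan, then
\(|(f\circ\gamma)'_t|\leq|Df|(\gamma_t)|\dot\gamma_t|\) for \(\ppi\)-a.e.\
\(\gamma\) and a.e.\ \(t\).
\end{itemize}
By a), the following monotone limits exist \(\mm\)-a.e.:
\[
D^\pm f(\nabla g)\coloneqq\lim_{\eps\to0^\pm}
\frac{|D(g+\eps f)|^2-|Dg|^2}{2\eps}.
\]
They satisfy \(D^-f(\nabla g)=-D^+(-f)(\nabla g)\) and
\begin{equation}\label{eq:CS}
|D^\pm f(\nabla g)|\leq|Df||Dg|,\quad\mm\text{-a.e.}
\end{equation}
\begin{definition}[Infinitesimal strict convexity \cite{Gigli}]\label{def:isc}
We say that \((\X,\sfd,\mm)\) is infinitesimally strictly convex if
\(D^+f(\nabla g)=D^-f(\nabla g)\) holds \(\mm\)-a.e., for every
\(f,g\in\LIP(\X)\). The common value is denoted by \(Df(\nabla g)\).
\end{definition}
In \cite{Gigli} the identity is required for all Sobolev functions, so our
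assumption is formally weaker. In a finite-dimensional normed space with the
Lebesgue measure, it says that the dual norm is differentiable away from the
origin, \emph{i.e.}, that the norm is strictly convex.

\subsection{Optimal transport}
We work with the cost \(\sfd^2/2\) and refer to \cite[Chapters 5 and
7]{Villani} for the general theory. Given
\(\mu_0,\mu_1\in\mathscr P_2(\X)\), let \(\OptGeo(\mu_0,\mu_1)\) be the set of
probability measures \(\ppi\) on \(\Geo(\X)\) such that
\((\e_0,\e_1)_\#\ppi\) is an optimal coupling of \(\mu_0\) and \(\mu_1\).
Every optimal coupling arises in this way.
\begin{definition}[Essential non-branching \cite{RS}]
A set \(G\subseteq\Geo(\X)\) is non-branching if any two of its elements that
agree on \([0,t]\), for some \(t>0\), coincide. The space is essentially
non-branching if every \(\ppi\in\OptGeo(\mu_0,\mu_1)\) with
\(\mu_0,\mu_1\ll\mm\) is concentrated on a non-branching set.
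\end{definition}
It is convenient to work with all the geodesics selected by a pair of
potentials.
\begin{definition}[Calibrated family]\label{def:cal}
Let \(Y_0,Y_1\subseteq\X\) be compact. Let \(\varphi\in C(Y_0)\) and
\(\psi\in C(Y_1)\) satisfy \(\psi(y)-\varphi(x)\leq\sfd^2(x,y)/2\) on
\(Y_0\times Y_1\). The associated calibrated family is
\[
\Gamma\coloneqq\big\{\gamma\in\Geo(\X)\,:\,\gamma_0\in Y_0,\ \gamma_1\in Y_1,\
\psi(\gamma_1)-\varphi(\gamma_0)=\ell(\gamma)^2/2\big\}.
\]
When \(\Gamma\neq\emptyset\), we put \(E_t\coloneqq\e_t(\Gamma)\),
\(L\coloneqq\max_\Gamma\ell\), \(\varphi_0\coloneqq\varphi\) and
\[
\varphi_t(z)\coloneqq\min_{x\in Y_0}\Big(\varphi(x)+\frac{\sfd^2(x,z)}{2t}\Big),
\quad\text{ for every }t\in(0,1)\text{ and }z\in\X.
\]
\end{definition}
The set \(\Gamma\) is compact, and \(\varphi_t\) is Lipschitz on bounded sets
for \(t>0\). Reversing time, or replacing \(Y_1\) by a compact subset, gives
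another calibrated family. Since \(E_s\) lies in the closed
\(L|s-t|\)-neighbourhood of the compact set \(E_t\), we have
\begin{equation}\label{eq:usc}
\lim_{s\to t}\mm(E_s\setminus E_t)=0,\quad\text{ for every }t\in[0,1].
\end{equation}
By Rockafellar's construction (see the proof of \cite[Theorem 5.10]{Villani}),
the geodesics whose endpoints lie in a given compact \(\sfd^2\)-cyclically
monotone set all belong to one calibrated family.
\begin{lemma}\label{lem:cal}
Let \(\Gamma\neq\emptyset\) be a calibrated family. Then the following hold:
\begin{itemize}
\item[\(\rm i)\)] For \(\gamma\in\Gamma\) and \(t\in[0,1)\), we have
\(\varphi_t(\gamma_t)=\varphi(\gamma_0)+t\ell(\gamma)^2/2
=\psi(\gamma_1)-(1-t)\ell(\gamma)^2/2\).
\item[\(\rm ii)\)] For \(\gamma\in\Gamma\) and \(0<t<t+h<1\), we have
\[
\lip\,\varphi_t(\gamma_t)\leq\ell(\gamma),\qquad
\varphi_t(\gamma_{t+h})-\varphi_t(\gamma_t)\geq
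\Big(h-\frac{h^2}{2(1-t)}\Big)\ell(\gamma)^2.
\]
\item[\(\rm iii)\)] If \(\gamma,\sigma\in\Gamma\) and \(\gamma_t=\sigma_t\),
then the curve equal to \(\gamma\) on \([0,t]\) and to \(\sigma\) on \([t,1]\)
belongs to \(\Gamma\).
\item[\(\rm iv)\)] Let \(0\leq t<t+\tau<1\) and \(z\in E_t\). If \(w\)
maximizes \(\varphi_{t+\tau}-\sfd^2(z,\cdot)/(2\tau)\) on \(E_{t+\tau}\), then
every geodesic from \(z\) to \(w\), parametrised on \([t,t+\tau]\), extends to
an element of \(\Gamma\).
\end{itemize}
\end{lemma}
\begin{proof}
Item i) is clear for \(t=0\). For \(t\in(0,1)\), \(\gamma\in\Gamma\) and
\(w\in\X\), inequality \eqref{eq:triangle} gives
\[
\psi(\gamma_1)-\frac{\sfd^2(w,\gamma_1)}{2(1-t)}\leq\varphi_t(w)\leq
\varphi(\gamma_0)+\frac{\sfd^2(\gamma_0,w)}{2t}.
\]
The two bounds agree at \(w=\gamma_t\), and there both have local Lipschitz
constant at most \(\ell(\gamma)\). This proves i) and the first part of ii).
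The lower bound at \(w=\gamma_{t+h}\) gives the second part.

For a Lipschitz curve \(\eta\) from \(Y_0\) to \(Y_1\), consider the deficit
\[
\delta(\eta)\coloneqq\frac12\int_0^1|\dot\eta_s|^2\,\d s
-\psi(\eta_1)+\varphi(\eta_0).
\]
It is non-negative, and it vanishes exactly on \(\Gamma\). Exchanging the
tails of \(\gamma\) and \(\sigma\) does not change the sum of their deficits,
whence iii).

For iv), take any \(w\in E_{t+\tau}\) and \(\gamma,\sigma\in\Gamma\) with
\(\gamma_t=z\) and \(\sigma_{t+\tau}=w\). Let \(\eta\) follow \(\gamma\) on
\([0,t]\), then any geodesic from \(z\) to \(w\), and then \(\sigma\) on
\([t+\tau,1]\). By i),
\[
\delta(\eta)=\varphi_t(z)+\frac{\sfd^2(z,w)}{2\tau}-\varphi_{t+\tau}(w).
\]
The right-hand side vanishes for \(w=\gamma_{t+\tau}\). Hence it vanishes at
every maximizer \(w\), and then \(\eta\in\Gamma\).
\end{proof}

\subsection{The Curvature-Dimension condition and measure contraction}
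Let \(K\in\R\) and \(N\in(1,\infty)\), and let \(\tau^{(t)}_{K,N}(\theta)\) be
the distortion coefficients of \cite{Sturm}. They are at least \(t\) if
\(K\geq0\), and equal to \(t^{1/N}(\sinh(t\kappa\theta)/\sinh(\kappa\theta))
^{1-1/N}\) with \(\kappa\coloneqq\sqrt{-K/(N-1)}\) if \(K<0\). Since
\(\sinh(tx)\geq t^{x\coth x}\sinh x\), for each \(R>0\) there is
\(\Lambda=\Lambda(K,N,R)\geq1\) such that
\begin{equation}\label{eq:tau}
\tau^{(t)}_{K,N}(\theta)^N\geq t^\Lambda,\quad\text{ for every }
t\in[0,1]\text{ and }\theta\leq R.
\end{equation}

The space satisfies \(\CD(K,N)\) if, for all boundedly supported probability
measures \(\mu_i=\rho_i\mm\), there is \(\ppi\in\OptGeo(\mu_0,\mu_1)\) such
that
\begin{equation}\label{eq:CD}
\int\rho_t^{1-\frac1{N'}}\d\mm\geq\int
\tau^{(1-t)}_{K,N'}(\ell(\gamma))\rho_0(\gamma_0)^{-\frac1{N'}}+
\tau^{(t)}_{K,N'}(\ell(\gamma))\rho_1(\gamma_1)^{-\frac1{N'}}\,\d\ppi(\gamma)
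\end{equation}
for all \(t\in[0,1]\) and \(N'\geq N\). Here \(\rho_t\) is the density of the
absolutely continuous part of \((\e_t)_\#\ppi\). The space satisfies
\(\CD_{loc}(K,N)\) if each point has a neighbourhood such that this holds for
the measures supported in it.

Following Ohta \cite{Ohta}, the space satisfies \(\MCP(K,N)\) if the following
holds for every \(y\in\X\) and every Borel set \(A\) with
\(0<\mm(A)<\infty\) (contained in \(B_{\pi\sqrt{(N-1)/K}}(y)\), if \(K>0\)).
There is a measure \(\ppi\) on the geodesics ending at \(y\) such that
\begin{equation}\label{eq:MCP}
(\e_0)_\#\ppi=\mm|_A,\qquad
(\e_t)_\#\big(\tau^{(1-t)}_{K,N}(\ell)^N\ppi\big)\leq\mm
\quad\text{for every }t\in[0,1].
\end{equation}
This condition gets weaker as \(K\) decreases. Our main theorem uses only a
common consequence of these notions.
\begin{definition}[Local contraction property]\label{def:LC}
We say that \((\X,\sfd,\mm)\) has the local contraction property if for every
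compact set \(B\subseteq\X\) there are \(r>0\) and \(\Lambda\geq1\) such that
\begin{equation}\label{eq:LC}
\mm(A_{t,y})\geq(1-t)^\Lambda\mm(A),\quad\text{ for all }y\in B,\
t\in(0,1)\text{ and compact }A\subseteq B_r(y).
\end{equation}
\end{definition}
\begin{proposition}\label{prop:LC}
Each of \(\CD(K,N)\), \(\CD_{loc}(K,N)\) and \(\MCP(K,N)\) implies the local
contraction property.
\end{proposition}
\begin{proof}
We may assume \(\mm(A)>0\). Under \(\MCP(K,N)\), evaluate \eqref{eq:MCP} on
\(A_{t,y}\) and use \eqref{eq:tau}. Under \(\CD_{loc}(K,N)\), compactness
gives \(r\leq1\) such that \eqref{eq:CD} is available in \(B_r(y)\) for all
\(y\in B\). Apply it to the normalised restrictions of \(\mm\) to \(A\) and to
\(\bar B_\eps(y)\), with \(\eps<r\). Let \(Z_\eps\) be the compact set of
\(t\)-intermediate points between these two sets. H\"older's inequality and
\eqref{eq:tau} yield
\[
\mm(Z_\eps)^{1/N}\geq\int\rho_t^{1-1/N}\,\d\mm\geq
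(1-t)^{\Lambda/N}\mm(A)^{1/N}.
\]
As \(\eps\searrow0\), the sets \(Z_\eps\) decrease to \(A_{t,y}\).
\end{proof}
We also record the globalization theorem, proved in \cite{CMi} for finite
measures and in \cite{Li} in general.
\begin{theorem}\label{thm:CMi}
Let \(K\in\R\) and \(N\in(1,\infty)\). An essentially non-branching metric
measure space satisfying \(\CD_{loc}(K,N)\) satisfies \(\CD(K,N)\).
\end{theorem}

\section{Existence of geodesic plans with small compression}
In this section we show that the measure \(\mm|_{E_a}\) can be moved along a
calibrated family with a compression that tends to \(1\) for short times.
Neither strict convexity nor non-branching is assumed. We first estimate the
measure of sets, and then turn this estimate into a plan.

\subsection{Contraction along a calibrated family}
\begin{lemma}\label{lem:hall}
Let \((\X,\sfd,\mm)\) have the local contraction property. Let
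\(\Gamma\neq\emptyset\) be a calibrated family and \(b_0\in(0,1)\). Then there
are \(C,h_0>0\) such that, for every \(t\in[0,b_0]\), \(h\in(0,h_0]\) and
compact \(A\subseteq E_t\), it holds that
\[
\mm(A^h)\geq e^{-Ch}\mm(A),\quad\text{ where }
A^h\coloneqq\{\gamma_{t+h}\,:\,\gamma\in\Gamma,\ \gamma_t\in A\}.
\]
\end{lemma}
\begin{proof}
Let \(r,\Lambda\) be given by Definition \ref{def:LC} for
\(B\coloneqq\bigcup_sE_s\). Fix \(\tau\in(0,1-b_0)\) with \(\tau L<r\), and
put \(h_0\coloneqq\tau/2\), \(C\coloneqq2\Lambda/\tau\) and
\(s\coloneqq h/\tau\). Define
\[
F(z,w)\coloneqq\varphi_{t+\tau}(w)-\frac{\sfd^2(z,w)}{2\tau},
\quad\text{ for }z\in A\text{ and }w\in E_{t+\tau}.
\]
For \(j\in\N\), choose a finite \(1/j\)-dense set
\(\{w_1,\ldots,w_M\}\subseteq E_{t+\tau}\). Let \(A_i\) consist of the points
\(z\in A\) for which \(i\) is the \emph{least} index maximizing
\(F(z,w_i)\). These sets form a Borel partition of \(A\). Let \(S_i\) be the
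set of \(s\)-intermediate points of pairs \((z,w_i)\) with \(z\in A_i\).

\step1 The sets \(S_i\) are pairwise disjoint. Indeed, let \(i<k\),
\(z\in A_i\) and \(z'\in A_k\). Then \(F(z,w_i)\geq F(z,w_k)\) and
\(F(z',w_k)>F(z',w_i)\). Adding these inequalities, we get
\[
\sfd^2(z,w_i)+\sfd^2(z',w_k)<\sfd^2(z,w_k)+\sfd^2(z',w_i).
\]
If \((z,w_i)\) and \((z',w_k)\) had a common \(s\)-intermediate point, then
applying \eqref{eq:triangle} at that point to the two terms on the right would
give the opposite inequality.

\step2 Fix an open set \(O\supseteq A^h\). We claim that, for \(j\) large,
\(A_i\subseteq B_r(w_i)\) and \(S_i\subseteq O\) for all \(i\). To see this,
consider along a sequence \(j\to\infty\) pairs \((z,w_i)\) with \(z\in A_i\),
together with \(s\)-intermediate points of them. A subsequence converges to a
pair \((\bar z,\bar w)\) and an \(s\)-intermediate point \(\bar q\) of it. By
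continuity, \(\bar w\) maximizes \(F(\bar z,\cdot)\) on \(E_{t+\tau}\). So
Lemma \ref{lem:cal} iv) gives \(\sfd(\bar z,\bar w)\leq\tau L<r\) and
\(\bar q\in A^h\). The claim follows.

\step3 For such \(j\), apply \eqref{eq:LC} to arbitrary compact subsets of the
\(A_i\) and sum over \(i\). By Step 1 and inner regularity, we obtain
\[
\mm(O)\geq(1-s)^\Lambda\mm(A)\geq e^{-2\Lambda s}\mm(A)=e^{-Ch}\mm(A).
\]
We conclude by taking the infimum over \(O\).
\end{proof}

\subsection{Polygonal construction of the plans}
\begin{theorem}[Geodesic plans with small compression]\label{thm:plans}
Let \(\Gamma\), \(b_0\) and \(C\) be as in Lemma \ref{lem:hall}. Then for
every \(0\leq a<b\leq b_0\) there is a finite measure \(\ppi\) on \(\Gamma\)
such that
\[
(\e_a)_\#\ppi=\mm|_{E_a},\qquad
(\e_s)_\#\ppi\leq e^{C(s-a)}\mm|_{E_s}\quad\text{for every }s\in[a,b].
\]
In particular, \(\mm(E_b)\geq e^{-C(b-a)}\mm(E_a)\).
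\end{theorem}
\begin{proof}
Take \(n\) so large that \(h\coloneqq(b-a)/n\leq h_0\). Put
\(t_k\coloneqq a+kh\) and \(R_k\coloneqq(\e_{t_k},\e_{t_{k+1}})(\Gamma)\).
Starting from \(\mu_0\coloneqq\mm|_{E_a}\), we define recursively measures
\(\mu_k\leq e^{Ckh}\mm|_{E_{t_k}}\). Given \(\mu_k\), Lemma \ref{lem:hall}
allows us to apply Lemma \ref{lem:strassen} to \(R_k\), \(\mu_k\) and
\(\nu\coloneqq e^{C(k+1)h}\mm|_{E_{t_{k+1}}}\). We get a measure on \(R_k\)
with first marginal \(\mu_k\), and we call \(\mu_{k+1}\) its second marginal.

Glueing these couplings, we obtain a measure on the set of chains
\((z_0,\ldots,z_n)\) with \((z_k,z_{k+1})\in R_k\) for all \(k\). By Lemma
\ref{lem:cal} iii), this set is the image of the compact set \(\Gamma\) under
the continuous map \((\e_{t_0},\ldots,\e_{t_n})\). Hence the measure lifts to
a measure \(\ppi_n\) on \(\Gamma\) with \((\e_{t_k})_\#\ppi_n=\mu_k\) for all
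\(k\).

Along a subsequence, \(\ppi_n\) converges narrowly to some \(\ppi\), and
\((\e_a)_\#\ppi=\mm|_{E_a}\). Given \(s\in[a,b]\), choose nodes \(s_n\to s\)
of the \(n\)-th subdivision. The curves in \(\Gamma\) are \(L\)-Lipschitz, so
\((\e_{s_n})_\#\ppi_n\rightharpoonup(\e_s)_\#\ppi\). Therefore
\((\e_s)_\#\ppi\leq e^{C(s-a)}\mm\). This measure is concentrated on \(E_s\),
which completes the proof.
\end{proof}

\section{Essential non-branching}
We now bring in strict convexity. Its only role is to identify the velocities
of different plans that are concentrated on the same calibrated family.

\subsection{The velocity of a calibrated plan}
Given a calibrated family \(\Gamma\) and \(t\in(0,1)\), fix a function
\(g_t\in\LIP(\X)\) that agrees with \(\varphi_t\) on a neighbourhood of
\(\bigcup_sE_s\). By Lemma \ref{lem:cal} ii), we have
\begin{equation}\label{eq:speed}
|Dg_t|\leq L,\quad\mm\text{-a.e.\ on }E_t.
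\end{equation}
\begin{proposition}\label{prop:velocity}
Let \((\X,\sfd,\mm)\) be infinitesimally strictly convex and \(0<t<b<1\). Let
\(\ppi\) be a finite measure on a calibrated family \(\Gamma\), such that
\(\mu_s\coloneqq(\e_s)_\#\ppi\leq M\mm\) for some \(M\) and all
\(s\in[t,b]\). Then
\[
\lim_{h\searrow0}\frac1h\bigg(\int f\,\d\mu_{t+h}-\int f\,\d\mu_t\bigg)
=\int Df(\nabla g_t)\,\d\mu_t,\quad\text{ for every }f\in\LIP(\X).
\]
\end{proposition}
\begin{proof}
We may assume that \(\ppi\) is a probability measure. Then its restriction to
\([t,b]\), reparametrised on \([0,1]\), is an \(\infty\)-test plan. For
\(u\in\LIP(\X)\), put
\(I_h(u)\coloneqq h^{-1}\int u(\gamma_{t+h})-u(\gamma_t)\,\d\ppi(\gamma)\).

For every \(G\in L^1(\mm)\), we have \(G\circ\e_s\to G\circ\e_t\) in
\(L^1(\ppi)\) as \(s\searrow t\). This is clear if \(G\) is continuous with
compact support, and it follows in general by approximation, because
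\(\mu_s\leq M\mm\). Taking \(G=|Du|\) and using property c), we get
\begin{equation}\label{eq:upper}
\lims_{h\searrow0}I_h(u)\leq\int|Du|(\gamma_t)\,\ell(\gamma)\,\d\ppi(\gamma)
\leq\frac12\int|Du|^2\,\d\mu_t+\frac12\int\ell^2\,\d\ppi.
\end{equation}
On the other hand, Lemma \ref{lem:cal} ii) and \(\mu_t\ll\mm\) give
\begin{equation}\label{eq:lower}
\limi_{h\searrow0}I_h(g_t)\geq\int\ell^2\,\d\ppi
\geq\frac12\int|Dg_t|^2\,\d\mu_t+\frac12\int\ell^2\,\d\ppi.
\end{equation}
Choose \(u=g_t+\eps f\) with \(\eps>0\), subtract \eqref{eq:lower} from
\eqref{eq:upper}, and divide by \(\eps\). Letting \(\eps\searrow0\), by
dominated convergence we obtain
\(\lims_hI_h(f)\leq\int D^+f(\nabla g_t)\,\d\mu_t\). The same inequality for
\(-f\) reads \(\limi_hI_h(f)\geq\int D^-f(\nabla g_t)\,\d\mu_t\). The two
bounds agree by assumption.
\end{proof}

\subsection{Overlap of two bundles of geodesics}
\begin{theorem}[The overlap is negligible]\label{thm:overlap}
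Let \((\X,\sfd,\mm)\) be infinitesimally strictly convex and have the local
contraction property. Let \(\Gamma\) be a calibrated family, and let
\(Z^1,Z^2\subseteq Y_1\) be disjoint compact sets. Put
\(\Gamma^i\coloneqq\{\gamma\in\Gamma:\gamma_1\in Z^i\}\). Then
\[
\mm\big(\e_t(\Gamma^1)\cap\e_t(\Gamma^2)\big)=0,
\quad\text{ for every }t\in[0,1].
\]
\end{theorem}
\begin{proof}
We may assume \(\Gamma^1,\Gamma^2\neq\emptyset\). The sets \(\Gamma^1\),
\(\Gamma^2\) and \(\Gamma^0\coloneqq\Gamma^1\cup\Gamma^2\) are calibrated
families. Define the compact sets
\[
E^i_t\coloneqq\e_t(\Gamma^i)\quad(i=1,2),\qquad
U_t\coloneqq E^1_t\cup E^2_t=\e_t(\Gamma^0),\qquad
D_t\coloneqq E^1_t\cap E^2_t.
\]
Since \(Z^1\) and \(Z^2\) are at positive distance, \(D_t\) is empty for \(t\)
close to \(1\). By \eqref{eq:usc}, the functions \(t\mapsto\mm(U_t)\) and
\(t\mapsto\mm(D_t)\) are upper semicontinuous. Suppose by contradiction that
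\(\mm(D_{a_0})>0\) for some \(a_0\in[0,1)\).

\step1 We can assume \(a_0>0\). Indeed, Theorem \ref{thm:plans} gives
\(\limi_{t\searrow0}\mm(E^i_t)\geq\mm(E^i_0)\), and thus
\[
\limi_{t\searrow0}\mm(D_t)=
\limi_{t\searrow0}\big(\mm(E^1_t)+\mm(E^2_t)-\mm(U_t)\big)\geq\mm(D_0).
\]
Now fix \(b_0\in(a_0,1)\) with \(D_{b_0}=\emptyset\). Choose \(C>0\) for which
Theorem \ref{thm:plans} holds for \(\Gamma^0,\Gamma^1,\Gamma^2\) up to time
\(b_0\), and for the time reversal of \(\Gamma^0\) up to time \(1-a_0\).

\step2 Fix \(a\in[a_0,b_0)\), and let \(b=a+h\) with \(0<h\leq b_0-a\).
Theorem \ref{thm:plans} provides measures \(\ppi^j\) on \(\Gamma^j\),
depending on \(h\), whose marginals \((\e_s)_\#\ppi^j=\rho^j_s\mm\) satisfy,
for every \(s\in[a,b]\),
\begin{equation}\label{eq:three}
\begin{aligned}
\rho^i_a&=\1_{E^i_a},&\qquad\rho^i_s&\leq e^{Ch}\1_{E^i_s}\quad(i=1,2),\\
\rho^0_b&=\1_{U_b},&\qquad\rho^0_s&\leq e^{Ch}\1_{U_s}.
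\end{aligned}
\end{equation}
Put \(\sigma_s\coloneqq\rho^1_s+\rho^2_s-\rho^0_s\). We claim that
\begin{equation}\label{eq:omega}
\omega(h)\coloneqq\sup_{s\in[a,b]}\|\sigma_s-\1_{D_a}\|_{L^1(\mm)}
\longrightarrow0,\quad\text{ as }h\searrow0.
\end{equation}
If \(0\leq\rho\leq e^{Ch}\1_S\) and \(\int\rho\,\d\mm\geq e^{-Ch}\mm(S')\),
then the identity \(|u|=2u^+-u\) gives
\[
\|\rho-\1_{S'}\|_{L^1(\mm)}\leq
3(e^{Ch}-1)\mm(S')+2e^{Ch}\mm(S\setminus S').
\]
This applies to \(\rho^i_s\) with \((S,S')=(E^i_s,E^i_a)\), as its mass is
\(\mm(E^i_a)\). It also applies to \(\rho^0_s\) with \((S,S')=(U_s,U_a)\), as
its mass is \(\mm(U_b)\geq e^{-Ch}\mm(U_a)\). So \eqref{eq:omega} follows from
\eqref{eq:usc} and from \(\1_{E^1_a}+\1_{E^2_a}-\1_{U_a}=\1_{D_a}\).

\step3 We prove that
\begin{equation}\label{eq:dini}
\limi_{h\searrow0}\frac{\mm(D_{a+h})-\mm(D_a)}{h}\geq-3C\,\mm(D_a).
\end{equation}
Fix \(f\in\LIP(\X)\), independent of \(h\), with \(0\leq f\leq1\) and \(f=1\)
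on \(D_a\). The function
\[
\Phi(s)\coloneqq\int f\sigma_s\,\d\mm
\]
is Lipschitz on \([a,b]\). The three plans are concentrated on \(\Gamma\), so
Proposition \ref{prop:velocity} applies to all of them with the \emph{same}
function \(g_s\). Hence the right derivative of \(\Phi\) at each
\(s\in[a,b)\) equals \(\int Df(\nabla g_s)\,\sigma_s\,\d\mm\). Now
\(\sigma_s\) vanishes outside \(E_s\), and \(|Df|=0\) holds \(\mm\)-a.e.\ on
\(D_a\) by property b). By \eqref{eq:CS} and \eqref{eq:speed}, it follows that
\[
\bigg|\int Df(\nabla g_s)\,\sigma_s\,\d\mm\bigg|\leq
L\,{\rm Lip}(f)\int_{\X\setminus D_a}|\sigma_s|\,\d\mm\leq
L\,{\rm Lip}(f)\,\omega(h).
\]
Therefore \(|\Phi(b)-\Phi(a)|\leq L\,{\rm Lip}(f)\,h\,\omega(h)\). At the two
endpoints, \eqref{eq:three} yields
\[
\sigma_b\leq\1_{D_b}+2(e^{Ch}-1),\qquad
\sigma_a\geq\1_{D_a}-(e^{Ch}-1).
\]
Multiplying by \(f\) and integrating, we arrive at
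\[
\mm(D_b)-\mm(D_a)\geq-3(e^{Ch}-1)\int f\,\d\mm-L\,{\rm Lip}(f)\,h\,\omega(h).
\]
By \eqref{eq:omega}, the left-hand side of \eqref{eq:dini} is thus at least
\(-3C\int f\,\d\mm\). Since \(D_a\) is compact, the infimum of
\(\int f\,\d\mm\) over the admissible functions \(f\) is \(\mm(D_a)\). This
proves \eqref{eq:dini}.

\step4 The function \(v(t)\coloneqq e^{4Ct}\mm(D_t)\) is upper semicontinuous,
with \(v(a_0)>0\) and \(v(b_0)=0\). So it attains a positive maximum over
\([a_0,b_0]\) at some \(a<b_0\). But \eqref{eq:dini} gives
\[
\limi_{h\searrow0}\frac{v(a+h)-v(a)}{h}\geq Cv(a)>0,
\]
a contradiction.
\end{proof}
\begin{corollary}\label{cor:unique}
Under the assumptions of Theorem \ref{thm:overlap}, \(\mm\)-a.e.\ point of
\(\X\) is the initial point of at most one element of \(\Gamma\).
\end{corollary}
\begin{proof}
Let \(s\in(0,1)\). By Lemma \ref{lem:cal} i), the restrictions of the elements
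of \(\Gamma\) to \([0,s]\), reparametrised on \([0,1]\), belong to the
calibrated family associated with the sets \(Y_0,E_s\) and the functions
\(s\varphi,s\varphi_s\). Given disjoint closed balls \(B^1,B^2\), apply
Theorem \ref{thm:overlap} to this family, with \(Z^i\coloneqq B^i\cap E_s\)
and \(t=0\). We find that the set
\[
\big\{x\,:\,\text{there are }\gamma,\sigma\in\Gamma\text{ with }
\gamma_0=\sigma_0=x,\ \gamma_s\in B^1,\ \sigma_s\in B^2\big\}
\]
is negligible. Two distinct geodesics differ at some rational time
\(s\in(0,1)\). So it suffices to take the union over rational \(s\) and over
the balls with rational radii centred in a countable dense set.
\end{proof}

\subsection{The main theorem}
\begin{theorem}[Essential non-branching and optimal maps]\label{thm:main}
Let \((\X,\sfd,\mm)\) be infinitesimally strictly convex. Suppose that it
satisfies \(\CD(K,N)\), \(\CD_{loc}(K,N)\) or \(\MCP(K,N)\) for some
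\(K\in\R\) and \(N\in(1,\infty)\), or more generally that it has the local
contraction property. Let \(\mu_0,\mu_1\in\mathscr P_2(\X)\) with
\(\mu_0\ll\mm\).

Then \(\OptGeo(\mu_0,\mu_1)\) has exactly one element, and this element is
concentrated on a Borel set on which \(\e_0\) is injective. In particular,
\((\X,\sfd,\mm)\) is essentially non-branching, and the optimal coupling of
\(\mu_0\) and \(\mu_1\) is unique and induced by a Borel map.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:LC}, the local contraction property holds in all
cases. Let \(\ppi,\ppi'\in\OptGeo(\mu_0,\mu_1)\). The coupling
\((\e_0,\e_1)_\#(\ppi+\ppi')/2\) is optimal, so its support \(\Sigma\) is
\(\sfd^2\)-cyclically monotone. Write \(\Sigma\) as an increasing union of
compact sets \(\Sigma_k\). For each \(k\), the geodesics with endpoints in
\(\Sigma_k\) belong to one calibrated family. Corollary \ref{cor:unique} then
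provides a negligible Borel set \(\mathcal N\) such that \(\e_0\) is injective
on
\[
G\coloneqq\big\{\gamma\in\Geo(\X)\,:\,(\gamma_0,\gamma_1)\in\Sigma,\
\gamma_0\notin\mathcal N\big\}.
\]
In particular, \(G\) is non-branching. Since \(\mu_0\ll\mm\), both \(\ppi\)
and \(\ppi'\) are concentrated on \(G\). By the Lusin--Souslin theorem,
\(\e_0(G)\) is Borel and \(\e_0|_G\) has a Borel inverse \(T\). Hence
\(\ppi=T_\#\mu_0=\ppi'\), and \(\e_1\circ T\) is the optimal map.
\end{proof}
\begin{remark}{\rm
Neither assumption can be removed. The plane with the \(\ell^\infty\)-norm and
the Lebesgue measure satisfies \(\CD(0,2)\), but it is not essentially
non-branching. The tripod with its length measure is infinitesimally strictly
convex and is not essentially non-branching either. It satisfies
\(\mm(A_{t,y})\geq\frac12(1-t)\mm(A)\), because the contraction is at most
two-to-one. So it matters that the factor in \eqref{eq:LC} tends to \(1\) as
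\(t\to0\).
\fr}\end{remark}

\section{Globalization and Poincar\'e inequality}
Combining Theorems \ref{thm:main} and \ref{thm:CMi}, we immediately obtain the
following result.
\begin{corollary}[Local-to-global property]\label{cor:global}
Let \(K\in\R\) and \(N\in(1,\infty)\). An infinitesimally strictly convex
metric measure space satisfying \(\CD_{loc}(K,N)\) satisfies \(\CD(K,N)\).
\end{corollary}
For the Poincar\'e inequality we only need geodesics to be almost everywhere
unique. The rest of the argument is von Renesse's \cite{vR}, which we include
for completeness.
\begin{corollary}[Poincar\'e inequality]\label{cor:PI}
Let \((\X,\sfd,\mm)\) be an infinitesimally strictly convex \(\MCP(K,N)\)
space. For every \(R>0\) there is \(C=C(K,N,R)\) such that
\[
\int_{B_r(o)}\big|f-f_{B_r(o)}\big|\,\d\mm\leq Cr\int_{B_{2r}(o)}g\,\d\mm
\]
for every \(o\in\X\), \(r\leq R\), \(f\in C(\X)\) and upper gradient \(g\) of
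\(f\). Here \(f_{B_r(o)}\) denotes the mean value of \(f\) on \(B_r(o)\).
\end{corollary}
\begin{proof}
We may assume \(K\leq0\). Put \(B\coloneqq B_r(o)\) and fix \(y\in B\). The
geodesics from \(\bar B\) to \(y\) form a calibrated family, with
\(\varphi=-\sfd^2(\cdot,y)/2\) and \(\psi=0\). By Corollary \ref{cor:unique},
\(\mm\)-a.e.\ \(x\in B\) is joined to \(y\) by a unique geodesic
\(\gamma^{x,y}\), which lies in \(B_{2r}(o)\). The set of pairs with a unique
geodesic is Borel, and \((x,y)\mapsto\gamma^{x,y}\) is continuous on it.

By uniqueness, the plan in \eqref{eq:MCP} with \(A=B\) is the image of
\(\mm|_B\) under \(x\mapsto\gamma^{x,y}\). Taking
\(\Lambda=\Lambda(K,N,2R)\) from \eqref{eq:tau}, we deduce that
\[
\int_Bg(\gamma^{x,y}_t)\,\d\mm(x)\leq2^\Lambda\int_{B_{2r}(o)}g\,\d\mm,
\quad\text{ for every }t\leq1/2.
\]
Since \(\gamma^{x,y}_t=\gamma^{y,x}_{1-t}\), for \(t\geq1/2\) the same bound
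holds when we fix \(x\) and integrate in \(y\). Consequently,
\[\begin{split}
\int_B\int_B|f(x)-f(y)|\,\d\mm(x)\,\d\mm(y)
&\leq2r\int_0^1\!\!\int_B\int_Bg(\gamma^{x,y}_t)\,\d\mm(x)\,\d\mm(y)\,\d t\\
&\leq2^{\Lambda+1}r\,\mm(B)\int_{B_{2r}(o)}g\,\d\mm.
\end{split}\]
Dividing by \(\mm(B)\) gives the statement with \(C=2^{\Lambda+1}\).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGS13} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Density of Lipschitz
functions and equivalence of weak gradients in metric measure spaces}, Rev.
Mat. Iberoam. 29 (2013).
\bibitem{AGS14} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure
spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163
(2014).
\bibitem{CH} F.~Cavalletti, M.~Huesmann, \emph{Existence and uniqueness of
optimal transport maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32
(2015).
\bibitem{CMi} F.~Cavalletti, E.~Milman, \emph{The globalization theorem for
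the Curvature-Dimension condition}, Invent. Math. 226 (2021).
\bibitem{CMo} F.~Cavalletti, A.~Mondino, \emph{Optimal maps in essentially
non-branching spaces}, Commun. Contemp. Math. 19 (2017).
\bibitem{CS} F.~Cavalletti, F.~Santarcangelo, \emph{Isoperimetric inequality
under measure-contraction property}, J. Funct. Anal. 277 (2019).
\bibitem{Deng} Q.~Deng, \emph{H\"older continuity of tangent cones in
\(\RCD(K,N)\) spaces and applications to nonbranching}, Geom. Topol. 29
(2025).
\bibitem{EB} S.~Eriksson-Bique, \emph{Characterizing spaces satisfying
Poincar\'e inequalities and applications to differentiability}, Geom. Funct.
Anal. 29 (2019).
\bibitem{Gigli} N.~Gigli, \emph{On the differential structure of metric
measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).
\bibitem{GRS} N.~Gigli, T.~Rajala, K.-T.~Sturm, \emph{Optimal maps and
exponentiation on finite-dimensional spaces with Ricci curvature bounded from
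below}, J. Geom. Anal. 26 (2016).
\bibitem{HL} B.-X.~Han, D.-Y.~Liu, \emph{On the geometry of Wasserstein
barycenter II: Riemannian rigidity, essential non-branching, and Finsler
models}, arXiv:2609.19564.
\bibitem{Kell} M.~Kell, \emph{Transport maps, non-branching sets of geodesics
and measure rigidity}, Adv. Math. 320 (2017).
\bibitem{KR} C.~Ketterer, T.~Rajala, \emph{Failure of topological rigidity
results for the measure contraction property}, Potential Anal. 42 (2015).
\bibitem{Li} Z.~Li, \emph{The globalization theorem for \(\CD(K,N)\) on
locally finite spaces}, Ann. Mat. Pura Appl. 203 (2024).
\bibitem{LV} J.~Lott, C.~Villani, \emph{Ricci curvature for metric-measure
spaces via optimal transport}, Ann. of Math. 169 (2009).
\bibitem{Mag} M.~Magnabosco, \emph{Example of an highly branching CD space},
J. Geom. Anal. 32 (2022).
\bibitem{NPS} F.~Nobili, E.~Pasqualetto, T.~Schultz, \emph{On master test
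plans for the space of BV functions}, arXiv:2109.04980.
\bibitem{NRV} F.~Nobili, F.~Renzi, F.~Vitillaro, \emph{Mosco-convergence of
Cheeger energies on varying spaces satisfying curvature dimension conditions},
arXiv:2511.13320.
\bibitem{Ohta} S.~Ohta, \emph{On the measure contraction property of metric
measure spaces}, Comment. Math. Helv. 82 (2007).
\bibitem{OS} S.~Ohta, K.-T.~Sturm, \emph{Non-contraction of heat flow on
Minkowski spaces}, Arch. Ration. Mech. Anal. 204 (2012).
\bibitem{Raj12} T.~Rajala, \emph{Interpolated measures with bounded density in
metric spaces satisfying the curvature-dimension conditions of Sturm}, J.
Funct. Anal. 263 (2012).
\bibitem{Raj16} T.~Rajala, \emph{Failure of the local-to-global property for
\(\CD(K,N)\) spaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2016).
\bibitem{RS} T.~Rajala, K.-T.~Sturm, \emph{Non-branching geodesics and optimal
maps in strong \(\CD(K,\infty)\)-spaces}, Calc. Var. Partial Differential
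Equations 50 (2014).
\bibitem{vR} M.-K.~von Renesse, \emph{On local Poincar\'e via transportation},
Math. Z. 259 (2008).
\bibitem{Schultz} T.~Schultz, \emph{Existence of optimal transport maps in
very strict \(\CD(K,\infty)\)-spaces}, Calc. Var. Partial Differential
Equations 57 (2018).
\bibitem{Strassen} V.~Strassen, \emph{The existence of probability measures
with given marginals}, Ann. Math. Statist. 36 (1965).
\bibitem{Sturm} K.-T.~Sturm, \emph{On the geometry of metric measure spaces.
I, II}, Acta Math. 196 (2006).
\bibitem{Villani} C.~Villani, \emph{Optimal transport. Old and new}, Springer,
2009.
\end{thebibliography}
\end{document}
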